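\documentclass[12pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\newtheorem*{ex}{Example}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\Mg}{\mathcal{M}_g}
\newcommand{\Ag}{\mathcal{A}_g}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\gon}{\operatorname{gon}}
\newcommand{\om}{\omega}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}

\title[Strata in moduli spaces of curves of large genus]
{Newton, Ekedahl--Oort and $a$-number strata in moduli spaces of curves
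of large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study how the Torelli locus meets the strata of the moduli space of
principally polarized abelian varieties in characteristic $p$. Given $c$, we
show that the intersection is transversal outside a subset of codimension
greater than $c$, once the genus exceeds an explicit bound which does not
depend on $p$. It follows that in large genus every component of every Newton or
Ekedahl--Oort stratum of expected codimension at most $c$ in the moduli space of
curves has the expected dimension. It also follows that the curves of
$a$-number at least $a$ form a normal locus of pure codimension $a(a+1)/2$.
\end{abstract}
\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$, let $g\ge 2$,
and let
$$\tau:\Mg\to\Ag$$
be the Torelli morphism over $k$. We call a locally closed subset
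$\YY\subset\Ag$ \emph{saturated} if, over every algebraically closed extension
of $k$, the condition $(X,\la)\in\YY$ depends only on the isomorphism class of
the polarized $p$-divisible group $(X[p^\infty],\la)$. Examples are the
$p$-rank and $a$-number strata, the Newton strata \cite{O1}, the Ekedahl--Oort
strata \cite{O2} and the central leaves \cite{O3}. All of these are
equidimensional. Since $\Ag$ is smooth, a subset $\YY$ of pure codimension $e$
has a preimage in $\Mg$ whose components have codimension at most $e$. The
problem is to decide when equality holds.

For a curve $C$ of $p$-rank $f$, let $N(C)\subset H^0(C,\om_C)$ be the space of
forms killed by a power of the Cartier operator. It has dimension $g-f$.
Consider the multiplication map
$$\mu_C:\Sym^2N(C)\to H^0(C,\om_C^2).$$
We prove the following.

\begin{thm}\label{mainthm}
Let $c\ge 1$ and $g\ge g_0(c):=5\cdot(2c)^{4\cdot 5^{c^2}}$.

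\noindent
(a) The curves $C$ for which $\mu_C$ is not injective lie in a closed subset of
$\Mg$ of codimension $>c$.

\noindent
(b) Let $\YY\subset\Ag$ be saturated of pure codimension $e$. If $e\le c$, then
every irreducible component of $\tau^{-1}(\YY)$ has codimension exactly $e$ in
$\Mg$. If $e>c$, then every component has codimension $>c$.
\end{thm}

Sections \ref{infsec} and \ref{intsec} contain the proof. Injectivity of
$\mu_C$ means that deformations of $C$ induce all deformations of the
local-local part of its polarized $p$-divisible group, so (b) follows from (a).
To prove (a), we take a quadratic relation between the forms in $N(C)$ which
holds along a subvariety of small codimension, and we apply Lie derivatives
to it. This produces a rational function on $C\times C$ whose only moving pole
is the diagonal and which is a ratio of two tensors of bounded rank. An
interpolation argument shows that such a function forces the gonality of $C$
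to be small, and this cannot happen in small codimension.

For the $p$-rank strata, Faber and van der Geer \cite{FG} proved that the
codimension is the expected one in every genus, and we use their theorem. Less
is known about the finer strata (see the survey \cite{P2}). Pries \cite{P1}
found the generic $a$-number in $p$-ranks $g-2$ and $g-3$. She also showed for
$p\ge5$ that the curves of $p$-rank $g-2$ and $a$-number $2$ form a nonempty
locus of codimension $3$. Achter and Pries \cite{AP} obtained results of the
same kind for Newton polygons. These arguments proceed by induction from small
genus, so they require control of the stratum there. To our knowledge, the
dimension of all components was not known for strata of arbitrary fixed
codimension, however large the genus. The conclusion of (b) can fail when the
genus is small compared with $e$ (see section \ref{smallsec}). Our bound $g_0(c)$
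is very large, and we do not determine the optimal one.

The idea of differentiating a relation between sections along a family of
curves goes back to Arbarello and Cornalba \cite{AC}. Formula \eqref{schiffer}
below is an algebraic version of the formula of Colombo, Pirola and Tortora
\cite{CPT} for the second fundamental form of the complex Torelli map. In
\cite{CFG} the rank of that form is bounded below for quadrics built from a
pencil. Here the quadric is not ours to choose, and Theorem \ref{gonthm} takes
the place of that bound. Its proof descends through varieties of bounded degree,
as is usual in the polynomial method (see, for instance, \cite{W}).

Here are two consequences of Theorem \ref{mainthm}. The first is immediate, and
the second is proved in section \ref{compsec}.

\begin{cor}
Let $g\ge g_0(c)$. The preimage in $\Mg$ of a Newton stratum, an Ekedahl--Oort
stratum or a central leaf of codimension $e\le c$ has pure codimension $e$.
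\end{cor}

\begin{cor}\label{acor}
Let $a\ge1$, $e=a(a+1)/2$ and $g\ge g_0(e+1)$. Then the locus $T_a\subset\Mg$
of curves of $a$-number at least $a$ is normal and Cohen--Macaulay of pure
codimension $e$. The generic curve of each of its components has $a$-number $a$
and $p$-rank $g-a$.
\end{cor}

\noindent
{\it Conventions}. The case $p=2$ is allowed. Symmetric powers are quotients of
tensor powers, so the dual of $\Sym^2N$ is the space of symmetric bilinear forms
on $N$. Statements about $\Mg$ and $\Ag$ are checked on \'etale covers by
schemes. We write $\gon(C)$ for the gonality of $C$ over an algebraically closed
field.

\section{Infinitesimal calculations}\label{infsec}

We begin with the relation between $\mu_C$ and transversality. This is a
standard application of deformation theory.

\begin{lem}\label{translem}
Let $C$ be a curve over $k$ such that $\mu_C$ is injective, and let
$\YY\subset\Ag$ be a saturated subset containing its Jacobian $(J,\la)$. Then
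the codimension of $\tau^{-1}(\YY)$ in $\Mg$ at $C$ equals the codimension of
$\YY$ in $\Ag$ at $(J,\la)$.
\end{lem}

\begin{proof}
Write $J[p^\infty]=Y\times Y'$, where $Y$ is local-local and $Y'$ is ordinary.
The polarization respects this decomposition, and the space of invariant
differentials on $Y$ is $N(C)$. Let $R_C$, $R_J$ and $S$ be the universal
equicharacteristic deformation rings of $C$, $(J,\la)$ and $(Y,\la)$. We refer
to \cite{I} and \cite{Me} for the deformation theory of $p$-divisible groups.

The $p$-divisible group $\GG$ over $R_J$ has a self-dual filtration
$\GG^m\subset\GG^0\subset\GG$, with $\GG^m$ multiplicative and $\GG/\GG^0$
\'etale, such that $\GG^0/\GG^m$ is a deformation of $(Y,\la)$. This gives
homomorphisms
$$S\to R_J\to R_C.$$
At any geometric point of $\Spec R_J$, the groups $\GG$ and $\GG^0/\GG^m$ have
the same polarized local-local part. A principally polarized ordinary group over
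an algebraically closed field is determined by its dimension. Hence the geometric
isomorphism class of $(\GG,\la)$ is constant on the fibers of
$\Spec R_J\to\Spec S$.

By Grothendieck--Messing theory, the tangent space of $R_J$ is the space of
symmetric bilinear forms on $H^0(\om_C)$, the tangent space of $S$ embeds in the
space of symmetric bilinear forms on $N(C)$, and the map between them is
restriction. The tangent map of $\tau$ sends $\xi\in H^1(C,\mathcal T_C)$ to
the form $(\om,\om')\mapsto\lan\xi,\om\om'\ran$. So the composite tangent map is
the transpose of $\mu_C$, which is surjective by assumption. Thus a minimal
system of generators of the maximal ideal of $S$ maps to a part of a regular
system of parameters, both in $R_J$ and in $R_C$. It follows that $S$ is regular
and that $R_J$ and $R_C$ are power series rings over $S$.

The preimage of $\YY$ in $\Spec R_J$ is closed. Since $\YY$ is saturated, it is
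the preimage of a subset $\Sigma\subset\Spec S$, and $\Sigma$ is closed because
$\Spec R_J\to\Spec S$ has a section. Both codimensions in the statement are
equal to the codimension of $\Sigma$.
\end{proof}

Now we examine what happens when $\mu_C$ has a kernel along a subvariety. If
$W$ is a space of sections of a line bundle on a curve $C$ with function field
$F$, then a ratio of two elements of $W\otimes F$ is a rational function on
$C\times C$. We let $W$ refer to the first factor and $F$ to the second. A divisor
on $C\times C$ is called \emph{fibral} if it is a sum of fibers of the two
projections.

\begin{prop}\label{rankprop}
Let $Z\subset\Mg$ be an irreducible subvariety of codimension $c$, and let
$\overline C$ be its geometric generic curve, with function field $F$. Assume
that $\mu_{\overline C}$ is not injective. Then there are a subspace
$W\subset H^0(\overline C,\om^2)$ with $\dim W\le c^2+1$, and nonzero elements
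$q,r\in W\otimes F$, such that the polar divisor of $r/q$ on
$\overline C\times\overline C$ is the sum of twice the diagonal and a fibral
divisor.
\end{prop}

For the rest of this section, $K=k(Z)$ and $C/K$ is the generic curve. Set
$$E=H^0(C,\om_C)\subset H=H^1_{dR}(C/K).$$
Let $V^g:H\to H^{(p^g)}$ be the map induced by the $g$-th iterate of the
Verschiebung of the Jacobian. On $E$ it is the $g$-th iterate of the linearized
Cartier operator. Thus
$$N:=E\cap\ker V^g$$
is a $K$-form of $N(\overline C)$. The subspace $\ker V^g$ is stable under the
Gauss--Manin connection $\nabla$, by functoriality. Choose a complement to $N$ in
$\ker V^g$ and extend it to a complement $\Lambda$ to $E$ in $H$. Then
\begin{equation}\label{horiz}
\nabla_\partial N\subset N\oplus\Lambda
\quad\text{for all }\partial\in\Der_k(K).
\end{equation}

We compute cohomology by resolving line bundles by their rational sections and
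principal parts. In this description, an element of $H$ is given by a pair
$(\alpha,f)$. Here $\alpha$ is a rational $1$-form and $f=(f_x)$ is a finite
collection of principal parts of functions, such that $\alpha-df_x$ is regular
at $x$ for every closed point $x$. The pairs $(dh,h)$, with $h$ a rational
function, represent zero. The subspace $E$ consists of the pairs $(\om,0)$. Since
$H/E=H^1(C,\OO_C)$, for every $f$ there is a unique rational form $\alpha(f)$
such that $(\alpha(f),f)$ represents an element of $\Lambda$. This form depends
linearly on $f$. If $f$ consists of the principal parts of a rational function
$h$, then $\alpha(f)=dh$.

In the same way, $H^1(C,\mathcal T_C)$ is the space of collections $\xi=(\xi_x)$
of principal parts of vector fields, modulo rational vector fields. For
$\om\in E$ we write $\xi\om$ for the collection $(\lan\xi_x,\om\ran)$.

Choose a basis $\om_1,\dots,\om_n$ of $N$. By assumption there is a nonzero
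quadratic form $Q$ in $n$ variables over $K$ such that
\begin{equation}\label{relation}
Q(\om_1,\dots,\om_n)=0 .
\end{equation}
Let $(b_{ij})$ be the matrix of second partial derivatives of $Q$. It is nonzero.
Otherwise $p=2$ and $Q$ is the square of a linear form over $\overline K$, so
that \eqref{relation} gives a linear relation between the $\om_i$.

\begin{lem}\label{Rlem}
The formula
$$R(\xi)=\sum_{i,j}b_{ij}\,\om_i\cdot\alpha(\xi\om_j)$$
defines a linear map $R:H^1(C,\mathcal T_C)\to H^0(C,\om_C^2)$, compatible with
extensions of $K$. It sends the tangent space of $Z$ into the image $N^2$ of
$\Sym^2N$.
\end{lem}

\begin{proof}
The Lie derivative along a rational vector field $v$ on $C$ acts on $1$-forms
by $L_v\om=d\lan v,\om\ran$. Applying it to \eqref{relation} gives
$$\sum_{i,j}b_{ij}\,\om_i\cdot d\lan v,\om_j\ran=0 .$$
Taking for $v$ a representative of $\xi_x$, we see that $R(\xi)$ is regular at
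$x$. The same identity shows that $R$ vanishes on the principal parts of any
rational vector field. So $R$ is well defined, and its construction commutes
with field extensions.

Let $\partial\in\Der_k(K)$. Lift it to a derivation $\tilde\partial$ of $K(C)$.
For every $x$ choose a lift $\partial_x$ preserving $\OO_{C,x}$, equal to
$\tilde\partial$ for almost all $x$. Up to sign, the Kodaira--Spencer class of
$\partial$ is $\xi=(\tilde\partial-\partial_x)$. For $\om\in E$, the class
$\nabla_\partial\om$ is represented by the pair $(L_{\tilde\partial}\om,\xi\om)$,
where $L_{\tilde\partial}$ is the Lie derivative on relative forms (see
\cite[\S3]{K}). Therefore \eqref{horiz} says that
$$L_{\tilde\partial}\om_j=\om_j'+\alpha(\xi\om_j)
\quad\text{with }\om'_j\in N .$$
Now apply $L_{\tilde\partial}$ to \eqref{relation}. If $\partial Q$ denotes the
form obtained by differentiating the coefficients of $Q$, we get
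$$(\partial Q)(\om_1,\dots,\om_n)+\sum_{i,j}b_{ij}\,\om_i\om'_j+R(\xi)=0 .$$
Hence $R(\xi)\in N^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rankprop}]
Let $W$ be the sum of $N^2$ and the image of $R$, with scalars extended to
$\overline K$. Since $k$ is perfect, the tangent space of $Z$ at its generic
point has codimension $c$ in $H^1(C,\mathcal T_C)$. So Lemma \ref{Rlem} gives
$\dim W\le c+\dim N^2$. The locus of curves of $p$-rank at most $f$ has pure
codimension $g-f$ by \cite[Theorem 2.3]{FG}, so $n\le c$. Taking the relation
\eqref{relation} into account, we obtain
$$\dim W\le c+\frac{c(c+1)}2-1\le c^2+1 .$$

Extend scalars to $F$, and let $y\in C(F)$ be the point given by the diagonal.
Let $z$ be a local parameter at $y$, and write $\om_j(y)$ for the value of
$\om_j/dz$ at $y$. Let $\eta=\alpha(f)$, where $f$ is the principal part $1/z$ at
$y$. The form $\eta$ has a pole of order exactly $2$ at $y$ and no other poles.
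If $\xi_y$ is the principal part $z^{-1}\,d/dz$ at $y$, then
\begin{equation}\label{schiffer}
R(\xi_y)=\beta\cdot\eta,\quad\text{where }
\beta=\sum_{i,j}b_{ij}\,\om_j(y)\,\om_i\in N\otimes F .
\end{equation}
The elements $\om_j(y)\in F$ are linearly independent over $\overline K$, and
$(b_{ij})\ne0$. Hence $\beta\neq0$.

Set $r=\beta\eta$ and $q=\beta\om_1$. Both lie in $W\otimes F$, and
$r/q=\eta/\om_1$. This function has a double pole at $y$. Its other poles are
zeroes of $\om_1$, and these are defined over $\overline K$.
\end{proof}

\section{Interpolation argument}\label{intsec}

\subsection{A bound for the gonality}

In this subsection $k$ can be any algebraically closed field. Let $C$ be a
smooth projective curve over $k$, and let $\Delta\subset C\times C$ be the
diagonal.

\begin{thm}\label{gonthm}
Let $L$ be a line bundle of degree $d$ on $C$, and let $W\subset H^0(C,L)$ be a
subspace of dimension $m+1$. Assume that there are nonzero elements
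$q,r\in W\otimes k(C)$ such that the polar divisor of $u=r/q$ is the sum of
$2\Delta$ and a fibral divisor. Then for every integer $M\ge2$ one has
$$\gon(C)\le\frac dM+(Mm^2)^{5^m}.$$
\end{thm}

The hypothesis says that almost all the moving zeroes of $q$ are also zeroes of
$r$. If there are many of them, we use them to find a hypersurface of bounded
degree through the curve. If there are few, they give a pencil of small degree.

Gonality does not change under extensions of algebraically closed fields, so we
may assume that $k$ is uncountable. Since $u$ has a pole along $\Delta$, we have
$m\ge1$. Let $\phi:C\to\PP^m$ be the morphism defined by $W$, and put
$\Gamma=\phi(C)$. Then $\deg\phi^*\OO(1)\le d$. We will need the following simple
fact.

\begin{lem}\label{alblem}
Let $X\subset\PP^m$ be an irreducible variety of positive dimension and degree
$\de$, and let $\rho$ be a morphism from its smooth locus $X^\circ$ to an abelian
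variety $J$. Then the abelian subvariety $J'\subset J$ generated by the
differences $\rho(x)-\rho(x')$ has dimension less than $\de^2$.
\end{lem}

\begin{proof}
For every proper abelian subvariety $J''\subset J'$, the map $X^\circ\to J/J''$
is not constant. So it is not constant on a general linear curve section of $X$.
There are only countably many such $J''$. Hence, for a very general linear curve
section $X_1$, the differences $\rho(x)-\rho(x')$ with $x,x'\in X_1\cap X^\circ$
generate $J'$. Thus $J'$ is a quotient of the Jacobian of the normalization of
$X_1$. The curve $X_1$ is irreducible of degree at most $\de$, so its geometric
genus is at most $(\de-1)(\de-2)/2$.
\end{proof}

The main step is the following alternative.

\begin{prop}\label{stepprop}
In the situation of Theorem \ref{gonthm}, let $X\subset\PP^m$ be an irreducible
variety of dimension $n$ and degree $\de$ containing $\Gamma$. Then at least one
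of the following holds:

\noindent
(i) $\Gamma$ lies in an irreducible variety of dimension $n-1$ and degree at most
$Mn^2\de^5$;

\noindent
(ii) $\gon(C)\le d/M+2\de^2$.
\end{prop}

\begin{proof}
Assume that (i) fails. By B\'ezout's theorem, we then have:
\begin{equation}\label{noforms}
\text{a form of degree $\le Mn^2\de^4$ vanishing on $\Gamma$ vanishes on $X$.}
\end{equation}
In particular, $\Gamma$ meets the smooth locus $X^\circ$. Indeed, suppose that
$X$ is singular. A general linear projection is finite and birational from $X$
onto a hypersurface of degree $\de$ in $\PP^{n+1}$, and it is an isomorphism over
the smooth locus of that hypersurface. A nonzero partial derivative of the
equation is then a form of degree $\de-1$ which vanishes on the singular locus
of $X$ but not on $X$. By \eqref{noforms} it does not vanish on $\Gamma$. Put
$C^\circ=\phi^{-1}(X^\circ)$.

We can regard $q$ and $r$ as linear forms on $\PP^m$ with coefficients in $k(C)$.
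Their ratio is then a rational function $\tilde u$ on the smooth variety
$X^\circ\times C$. Let $D_0$ and $D_\infty$ be its divisors of zeroes and poles.
The function $\tilde u$ is a unit at the generic point of $\Gamma\times C$, so we
can pull these divisors back to $C^\circ\times C$. Remove the fibral components of
the pull-backs and take closures. This gives effective divisors $P_0$ and
$P_\infty$ on $C\times C$, and $P_0-P_\infty$ is the non-fibral part of the
divisor of $u$. By the hypothesis on $u$,
$$P_\infty=2\Delta+B,\quad\text{where }B=\min(P_0,P_\infty).$$
A subscript $y\in C$ will denote restriction to the fiber over $y$ of the second
projection. Let $\ell$ be the degree of $P_{\infty,y}$. Then $B_y$ has degree
$\ell-2$.

\smallskip
\noindent{\it Step 1: we have $\gon(C)\le\de^2\ell$.}
The line bundle $\OO(D_\infty)$ defines a morphism
$$\rho:X^\circ\to\Pic(C),\qquad x\mapsto\OO(D_\infty)|_{\{x\}\times C}.$$
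On $C^\circ$, the map $x\mapsto\OO(P_\infty)|_{\{x\}\times C}$ differs from
$\rho\circ\phi$ by a constant. By Lemma \ref{alblem}, the endomorphism of the
Jacobian of $C$ induced by this map has image of dimension less than $\de^2$. The
map $y\mapsto\OO(P_{\infty,y})$ comes from the transposed correspondence, so it
induces the dual endomorphism, whose image has the same dimension. Therefore the
map
$$C^{\de^2}\to\Pic(C),\qquad
(y_i)\mapsto\OO\Big(\sum_i P_{\infty,y_i}\Big)$$
has fibers of positive dimension. On the other hand, the divisor
$\sum_iP_{\infty,y_i}$ contains all the points $y_i$, so it determines $(y_i)$ up
to finitely many choices. We obtain two distinct, linearly equivalent effective
divisors of degree $\de^2\ell$, as required.

\smallskip
\noindent{\it Step 2: equations for $B_y$.}
Let $y$ be a general point of $C$. Then $q_y$ and $r_y$ are linear forms over $k$,
and the function $u_y=r_y/q_y$ on $X^\circ$ has divisor $D_{0,y}-D_{\infty,y}$.
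These two divisors have no common component, because $D_0\cap D_\infty$ has
codimension at least $2$. Since $B$ has no fibral components, $B_y$ is supported
in $C^\circ$, and there we have
\begin{equation}\label{Bineq}
B_y\le\min(\phi^*D_{0,y},\phi^*D_{\infty,y}).
\end{equation}
If $n=1$, this gives $B_y=0$ and $\ell=2$, so (ii) follows from Step 1. From now
on let $n\ge2$.

Choose linear forms $z_0,\dots,z_n$ with no common zero on $X$. The homogeneous
coordinate ring of $X$ is finite of generic rank $\de$ over the polynomial ring
$S=k[z_0,\dots,z_n]$. Let $T$ be a variable. The norm of $q_yT-r_y$ is a nonzero
polynomial in $T$ which vanishes at $T=u_y$. Since $S$ is normal, its
coefficients are forms of degree $\de$ in $S$. Divide this polynomial by the
greatest common divisor of its coefficients and call the result $\chi_y(T)$. Let
$I_y\subset S$ be the ideal generated by the coefficients of $\chi_y$.

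We claim that the pull-back to $C$ of every form in $I_y$ vanishes on the divisor
$B_y$. Let $x\in X^\circ$, and dehomogenize by a coordinate $z_i$ which does not
vanish at $x$. In the factorial ring $\OO_{X,x}$ write $u_y=h_0/h_\infty$, where
$h_0$ and $h_\infty$ are local equations of $D_{0,y}$ and $D_{\infty,y}$. They
are coprime, so by Gauss's lemma $h_\infty T-h_0$ divides $\chi_y(T)$ in
$\OO_{X,x}[T]$. Hence all coefficients of $\chi_y$ lie in the ideal
$(h_0,h_\infty)$. Together with \eqref{Bineq}, this proves the claim.

The generators of $I_y$ have the same degree $\de'\le\de$ and no common factor.
So either $I_y=S$, or $I_y$ contains two coprime forms of degree $\de'\ge1$. The
quotient of $S$ by two such forms has Hilbert series
$(1+w+\dots+w^{\de'-1})^2/(1-w)^{n-1}$. In both cases, for all $t\ge0$,
\begin{equation}\label{hilb}
\dim(S/I_y)_t\le\de^2\binom{t+n-2}{n-2}.
\end{equation}

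\smallskip
\noindent{\it Step 3: interpolation.}
Set $s=Mn\de^3$ and $t=n\de s=Mn^2\de^4$. Choose general points
$y_1,\dots,y_{s^2}$ of $C$. The divisors $B_{y_i}$ are pairwise disjoint, again
because $B$ has no fibral components. Since $s^2\de^2n(n-1)<t^2$, we have
$$s^2\de^2\binom{t+n-2}{n-2}<\binom{t+n}{n}=\dim S_t .$$
By \eqref{hilb}, there is a nonzero form $G\in S_t$ lying in all the ideals
$I_{y_i}$. It does not vanish on $X$, so by \eqref{noforms} it does not vanish on
$\Gamma$. Thus $\phi^*G$ is a nonzero section of a line bundle of degree at most
$td$, and it vanishes on $\sum_iB_{y_i}$. This gives $s^2(\ell-2)\le td$, that is,
$$\ell\le2+\frac{d}{M\de^2}.$$
Combining this with Step 1, we get (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{gonthm}]
Apply Proposition \ref{stepprop} repeatedly, starting with $X=\PP^m$. After $j$
uses of alternative (i), the curve $\Gamma$ lies in a variety of dimension $m-j$
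and degree at most $(Mm^2)^{(5^j-1)/4}$. Since $\Gamma$ is a curve, alternative
(ii) occurs for some $j\le m-1$. At that stage $2\de^2\le(Mm^2)^{5^m}$.
\end{proof}

\subsection{End of the proof}

We return to characteristic $p$. The following bound is well known, and we recall
why wild ramification does not affect it.

\begin{lem}\label{gonlem}
If $\overline C$ is the geometric generic curve of an irreducible subvariety of
codimension $c$ in $\Mg$, then $\gon(\overline C)\ge(g+2-c)/2$.
\end{lem}

\begin{proof}
Put $\gamma=\gon(\overline C)$. A function of minimal degree is not a $p$-th
power, so it defines a separable map to $\PP^1$. For a separable map
$\pi:C\to\PP^1$ of degree $\gamma$, the first-order deformations of the pair
$(C,\pi)$ are the sections of $\pi^*\mathcal T_{\PP^1}/\mathcal T_C$. This is a
torsion sheaf of length $2g-2+2\gamma$. The group $\operatorname{PGL}_2$ acts on
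such pairs with finite stabilizers. Hence $3g-3-c\le2g+2\gamma-5$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
(a) On each reduced $p$-rank stratum the spaces $N(C)$ form a vector bundle. So
the locus where $\mu_C$ is not injective is constructible. Suppose that its
closure has codimension at most $c$. Then it contains the generic point of an
irreducible subvariety of codimension at most $c$. Let $\overline C$ be the
geometric generic curve.

By Proposition \ref{rankprop}, Theorem \ref{gonthm} applies to $\overline C$ with
$d=4g-4$ and $m\le c^2$. Take $M=16$ and put $b=(16c^4)^{5^{c^2}}$, so that
$g_0(c)=5b$. Using Lemma \ref{gonlem}, we find
$$\frac{g+2-c}{2}\le\gon(\overline C)\le\frac{g-1}{4}+b .$$
Hence $g\le4b+2c-5<5b$, contrary to the assumption on $g$.

(b) Let $Z$ be an irreducible component of $\tau^{-1}(\YY)$. It has codimension
at most $e$. Suppose that its codimension is at most $c$. By (a), we can choose
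a $k$-point $C$ of $Z$ which lies on no other component and for which $\mu_C$ is
injective. By Lemma \ref{translem}, $Z$ has codimension $e$. This proves both
assertions.
\end{proof}

\section{Complements}\label{compsec}

\subsection{The $a$-number loci}

Let $\mathcal H$ be the de Rham bundle on $\Mg$, let $\mathcal E$ be the Hodge
subbundle, and let $\mathcal D=\ker V$. Both subbundles are Lagrangian, and
$\mathcal D$ is horizontal. At a curve $C$ their fibers intersect in the kernel
$A(C)\subset N(C)$ of the Cartier operator, whose dimension is the $a$-number.

We give $T_a$ its scheme structure as a degeneracy locus of the map
$\mathcal E\to\mathcal H/\mathcal D$. Locally we can choose a Lagrangian
complement to both $\mathcal E$ and $\mathcal D$, and then this map is given by a
symmetric matrix. Thus $T_a$ is locally the pull-back of the variety of symmetric
matrices of corank at least $a$. That variety is Cohen--Macaulay of codimension
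$a(a+1)/2$ in every characteristic \cite{Ku}.

\begin{lem}\label{tanlem}
If $C$ has $a$-number exactly $a$, then the tangent space to $T_a$ at $C$ is the
annihilator of $\mu_C(\Sym^2A(C))$ in $H^1(C,\mathcal T_C)$.
\end{lem}

\begin{proof}
At $C$, the map $\mathcal E\to\mathcal H/\mathcal D$ has kernel $A(C)$ and
cokernel $A(C)^*$. A vector $\xi$ is tangent to $T_a$ exactly when the derivative
along $\xi$ induces the zero map from the kernel to the cokernel. Since
$\mathcal D$ is horizontal, this derivative is computed by $\nabla_\xi$. So it is
the Kodaira--Spencer form $(\om,\om')\mapsto\lan\xi,\om\om'\ran$ on $A(C)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{acor}]
By the dimension formula of \cite{O2}, the locus of $a$-number at least $a$ in
$\Ag$ consists of one Ekedahl--Oort stratum of codimension $e$, which has
$a$-number $a$ and $p$-rank $g-a$, together with finitely many strata of larger
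codimension. We apply Theorem \ref{mainthm} with $c=e+1$. The preimages of the
smaller strata have codimension greater than $e$, while every component of $T_a$
has codimension at most $e$. So $T_a$ has pure codimension $e$, and its generic
curves are as stated. Having the expected codimension, $T_a$ is Cohen--Macaulay.

The same theorem shows that both $T_{a+1}$ and the locus where $\mu_C$ is not
injective have codimension at least $e+2$ in $\Mg$. Outside these two subsets
$T_a$ is smooth by Lemma \ref{tanlem}. Hence $T_a$ is normal by Serre's criterion.
\end{proof}

\begin{rem}
Known results imply that $T_a$ is nonempty for large $g$. Van der Geer's formula
\cite{G} expresses the class of the corresponding locus in $\Ag$ as a nonzero
polynomial in the odd Chern characters of the Hodge bundle. These classes are
algebraically independent in the stable cohomology of $\Mg$ \cite{Mi}, and the
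$\mathbb Q_l$-cohomology of $\Mg$, for $l\ne p$, does not depend on the
characteristic.
\end{rem}

\subsection{Small genus}\label{smallsec}

Lemma \ref{tanlem} gives a weaker bound with no restriction on $g$. It is the
analogue of the bound of Teixidor i Bigas \cite{T} for theta-characteristics.

\begin{prop}
For all $g\ge2$ and $a\ge1$, every component of $T_a$ has codimension at least
$2a-1$. In particular, every component of $T_2$ has codimension $3$.
\end{prop}

\begin{proof}
Replacing $a$ by a larger number, we may assume that a general curve $C$ of the
component has $a$-number exactly $a$. The nonzero forms in $A(C)$ have $a$
different orders of vanishing at a given point. Their pairwise products therefore
have at least $2a-1$ different orders. Now apply Lemma \ref{tanlem}.
\end{proof}

\begin{ex}
The Hermitian curve $y^p+y=x^{p+1}$ has genus $g=p(p-1)/2$ and is superspecial,
that is, it has $a$-number $g$ (see \cite{E}). For $p\ge5$ the expected codimension
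$g(g+1)/2$ of $T_g$ exceeds $3g-3$. So some lower bound on the genus is necessary
in Theorem \ref{mainthm}.
\end{ex}

We do not know whether $g_0(c)$ can be replaced by a polynomial in $c$. Since the
estimate in Proposition \ref{rankprop} is quadratic, it would suffice to prove
Theorem \ref{gonthm} with a polynomial dependence on $m$.

\end{document}
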